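\documentclass[10pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\gh}{\gamma_{\mathrm{hor}}}
\newcommand{\gv}{\gamma_{\mathrm{ver}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\tp}{^{\mathsf t}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\spr}{spr}

\title{The dynamical phase transition of the hard-core model\\ on finite triangular lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study the Glauber dynamics of the hard-core model on growing triangular grids at fixed fugacity $\lambda$, and prove that its behavior changes exactly at Baxter's point $\lambda_c=(11+5\sqrt5)/2$. For every $\lambda<\lambda_c$, the mixing time on $N$ sites is of order $N\log N$ and the infinite-volume Gibbs measure is unique. For every $\lambda>\lambda_c$, the mixing time and the tunneling times between the three phases are exponential in $\sqrt N$. On the $2K\times3L$ grid with $K\ge2L$ we compute the exponential rate exactly. The proof extracts an integer-valued conserved quantity from the commuting transfer matrices and shows that it is a quasi-local deformation of a count of defects. Together with positivity, this controls arbitrary boundary conditions in a model that has no monotonicity.
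\end{abstract}

\section{Introduction}

The \emph{hard-core model} with fugacity $\lambda$ gives each independent set $I$ of a graph a probability proportional to $\lambda^{|I|}$. On the triangular lattice it is also called the \emph{hard hexagon model}. It has three densest configurations, one on each sublattice.

Zocca \cite{Z} analyzed its single-site dynamics on a fixed $2K\times3L$ periodic grid as $\lambda\to\infty$. He showed that the mixing time and the tunneling times between the densest configurations are $\lambda^{\min\{K,2L\}+1+o(1)}$. For phase transitions and for sampling algorithms the limits must be taken the other way, with $\lambda$ fixed and the grid growing. Entropy then matters, and the energy landscape no longer determines the answer.

Baxter's solution \cite{B80,B82} predicts a transition at
\[
\lambda_c=\tfrac12(11+5\sqrt5)\approx11.09,
\]
and Baxter and Pearce \cite{BP} computed the correlation length and the interfacial tension. These calculations start from exact finite-volume identities, but rely on assumptions about analyticity and about which eigenvalues dominate. Rigorous results for the dynamics have stayed far from $\lambda_c$. Strong spatial mixing, which implies fast mixing, is known for $\lambda\le0.961$ \cite{SSSY}, and Greenberg and Randall \cite{GR} proved slow mixing for large $\lambda$. The sharp results for the planar Ising and Potts models \cite{CGMS,M,GL} rest on monotonicity or on the random-cluster representation. Neither is available here.

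We prove that mixing is optimally fast for all $\lambda<\lambda_c$ and exponentially slow for all $\lambda>\lambda_c$. In the slow regime we find a free energy barrier that extends Zocca's energy barrier to finite fugacity, and we show that it gives the exact rate when $K\ge2L$.

The main obstacle is that a spectral gap for the transfer matrix is not enough. A boundary condition on $n$ sites can have probability $e^{-Cn}$, which outweighs the gap at all distances $o(n)$, whereas the dynamics must be controlled under every boundary condition. We proceed in three steps. The winding number of the commuting transfer matrices defines an integer-valued operator $W$ that bounds the whole spectrum. This operator is a sum of quasi-local terms, and a quasi-local unitary conjugates it to a classical count of defects. Finally, a \emph{nonnegative} vector with few defects is shown to overlap substantially with the vacuum.

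Several tools are borrowed. The locality of logarithmic derivatives of transfer matrices goes back to L\"uscher \cite{L}, and quasi-local charges are reviewed in \cite{IMPZ}. The unitary is the spectral flow of \cite{HW,BMNS}. The computation of the eigenvalue splitting is a rigorous version of those in \cite{BP,KP}. The passage from the bulk to the boundary is in the spirit of \cite{MOS}, and the sweeping arguments adapt the path bounds of \cite{M,BKMP}.

\section{Model description and main results}

We identify the triangular lattice with $\Z^2$, where $v$ is adjacent to $v\pm(1,0)$, $v\pm(0,1)$ and $v\pm(1,1)$. The $2K\times3L$ \emph{triangular grid} $\Lambda$ of \cite{Z} is the quotient by the periods $(3L,0)$ and $(K,2K)$. It has $N=6KL$ sites. Let $\mu(\sigma)\propto\lambda^{|\sigma|}$ be the Gibbs measure on its hard-core configurations.

The \emph{Glauber dynamics} picks a uniform site and resamples it from $\mu$ given the other sites. We write $\rho$ for its spectral gap, $\mathcal E$ for its Dirichlet form, and $\tmix$ for its mixing time at total variation distance $1/4$. The lazy version of the Metropolis chain of \cite{Z} is the same chain slowed down by a constant factor, so the results apply to it as well.

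Throughout, $\lambda$ is fixed and $L\to\infty$, with $K/L$ in a compact subset of $(0,\infty)$. A \emph{rectangle} is a product of two intervals of $\Z$, and a \emph{boundary condition} is a hard-core configuration outside it.

\begin{thm}[Fast mixing below $\lambda_c$]\label{thm:fast}
Let $0<\lambda<\lambda_c$. Then:
\begin{itemize}
\item[\textup{(i)}] $\tmix=\Theta(N\log N)$ and $\rho=\Theta(1/N)$;
\item[\textup{(ii)}] on every rectangle $R$ the mixing time is $O(|R|\log(2|R|))$, uniformly in the boundary condition;
\item[\textup{(iii)}] the model has a unique Gibbs measure on the infinite triangular lattice.
\end{itemize}
\end{thm}

Baxter parametrizes the fugacity by $p\in(-1,1)$:
\begin{equation}\label{eq:lambda}
\lambda=\Big(\frac{\vartheta(2)}{\vartheta(1)}\Big)^5,\qquad
\vartheta(x)=\sin\frac{\pi x}5\prod_{k\ge1}\Big(1-2p^k\cos\frac{2\pi x}5+p^{2k}\Big).
\end{equation}
This is continuous in $p$, equals $\lambda_c$ at $p=0$, and tends to $0$ and $\infty$ as $p\to-1$ and $p\to1$. So we may take $p<0$ when $\lambda<\lambda_c$ and $p>0$ when $\lambda>\lambda_c$. For $p>0$ define
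\begin{equation}\label{eq:gamma}
\gamma(s)=4\sum_{k\ge1}\frac{p^{5k/6}}{k(1-p^{5k/3})}\sin\frac{2\pi k}3\sin\frac{2\pi ks}3,\qquad
\gh=\max_{0\le s\le3/2}\gamma(s),\qquad \gv=\gamma(\tfrac12)+\gamma(1).
\end{equation}
Both constants are positive. They are the cost per site of a horizontal interface and the cost per row of a pair of vertical interfaces.

\begin{thm}[Slow mixing and tunneling above $\lambda_c$]\label{thm:slow}
Let $\lambda>\lambda_c$ and $\Gamma=\min\{2K\gv,\,6L\gh\}$. Then:
\begin{itemize}
\item[\textup{(i)}] both $\tmix$ and $1/\rho$ lie between $e^{\Gamma-o(L)}$ and $e^{6L\gh+o(L)}$;
\item[\textup{(ii)}] there are disjoint sets of configurations $\mathcal X_0,\mathcal X_1,\mathcal X_2$, permuted cyclically by the unit translation and each of measure $\frac13-o(1)$, with the following property: for the chain started from $\mu(\cdot\mid\mathcal X_0)$, the hitting times of $\mathcal X_1$ and of $\mathcal X_1\cup\mathcal X_2$ obey the bounds in \textup{(i)}, in expectation and with probability tending to one;
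\item[\textup{(iii)}] $\gv\ge\frac32\gh$. Hence for $K\ge2L$ all these times equal $e^{6L\gh+o(L)}$.
\end{itemize}
\end{thm}

As $\lambda\to\infty$ one has $\gh\sim\frac13\log\lambda$ and $\gv\sim\frac12\log\lambda$. Thus $\Gamma\sim\min\{K,2L\}\log\lambda$, the extensive part of the barrier in \cite{Z}. As $\lambda\downarrow\lambda_c$, both constants vanish like $(\lambda-\lambda_c)^{5/6}$.

We do not treat $\lambda=\lambda_c$, and we prove no limit law for the tunneling times. When $2K\gv<6L\gh$, Theorem~\ref{thm:slow} gives the order $e^{\Theta(L)}$, but its two exponents differ.

Section~\ref{sec3} establishes the structure of the transfer matrix, and Section~\ref{sec4} deduces the two theorems. The letters $c,C$ denote positive constants that do not depend on the size of the system.

\section{Transfer matrix analysis}\label{sec3}

A \emph{row} is a hard-core configuration $\xi$ on the ring $\Z_n$, and $e_\xi$ is the corresponding basis vector. The transfer matrix is
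\[
\mathsf T(\xi,\eta)=\lambda^{(|\xi|+|\eta|)/2}\prod_{i}(1-\xi_i\eta_i)(1-\xi_i\eta_{i+1}).
\]
Let $\kappa_n$ be its Perron--Frobenius eigenvalue, $\psi>0$ the unit eigenvector, and $T=\mathsf T/\kappa_n$. We write $T_n$ when the ring must be specified. The cyclic shift $S$, suitably oriented, commutes with $T$ and satisfies $T\tp=TS$. So $T$ is normal. Put $Q=TT\tp=|T|^2$. For $n=3L$, the $K$ even rows of $\Lambda$ have joint law proportional to $\prod_iQ(\xi^{(i)},\xi^{(i+1)})$.

When $\lambda>\lambda_c$ we take $n$ to be a multiple of three. Define the diagonal operator
\[
W_0(\xi)=|\xi|\quad(\lambda<\lambda_c),\qquad\qquad W_0(\xi)=\frac n3-|\xi|+\sum_i\xi_{i-1}\xi_{i+1}\quad(\lambda>\lambda_c).
\]
In the second case, two consecutive particles at distance $d$ contribute $d/3-1+\one_{d=2}$. This is $0$ for $d=3$ and at least $1/3$ otherwise. Hence $W_0$ vanishes exactly on the three \emph{periodic rows}, those with a particle at every third site.

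\begin{thm}[Structural properties of the transfer matrix]\label{thm:struct}
Let $\lambda\ne\lambda_c$ and let $n$ be large. There is a unitary $U$ commuting with $S$ such that $W=UW_0U^*$ commutes with $T$, and the following hold.
\begin{itemize}
\item[\textup{(i)}] $|T|\le e^{-mW}$ and $\kappa_n=\kappa^n(1+O(e^{-cn}))$, for constants $m,\kappa>0$.
\item[\textup{(ii)}] $U$ extends to a unitary on $(\C^2)^{\otimes n}$. Let $A$ be supported on $X\subset\Z_n$, and let $X_d$ be the $d$-neighborhood of $X$. There is a unitary $U_{X,d}$ supported on $X_d$ such that replacing $U$ by $U_{X,d}$ changes $U^*AU$ and $UAU^*$ by at most $n^Ce^{-cd/\log^2n}\|A\|$. If $d\le n/5$, then $U_{X,d}$ is a tensor product over the components of $X_d$, and the factor of an interval depends only on its length and on $d$.
\item[\textup{(iii)}] If $\lambda>\lambda_c$, the eigenvalues of $Q$ on $\ker W$ are $1,1-\Delta,1-\Delta$, where $\Delta\asymp n^{-1/2}e^{-\gh n}$. On the orthogonal complement, $|T|\le e^{-\gv+o(1)}$.
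\end{itemize}
\end{thm}

Counting rows with $W_0\le k$ and using (i), we obtain
\begin{equation}\label{eq:count}
\operatorname{rank}\one_{W\le k}\le n^{Ck}\quad(k\ge1),\qquad \Tr\big(\one_{W>k}|T|^h\big)\le e^{-m(k+1)h/2}\quad(k\ge0,\ h\ge C\log n).
\end{equation}

\subsection{The commuting family}

Let $a,b,c,d\in\{0,1\}$ be the corners of a unit square, listed counterclockwise from the bottom left. Its weight is zero if some side has two occupied endpoints. Otherwise it is $\omega_1$ if no corner is occupied, $\omega_2$ if only $a$ or only $c$ is, $\omega_3$ if only $b$ or only $d$ is, $\omega_4$ if $a$ and $c$ are, and $\omega_5$ if $b$ and $d$ are. Here
\[
\omega_1=\frac{\vartheta(3-x)}{\vartheta(3)},\quad
\omega_2=\frac{\vartheta(1-x)}{\vartheta(1)},\quad
\omega_3=\frac{\vartheta(-x)}{\sqrt{\vartheta(1)\vartheta(2)}},\quad
\omega_4=\frac{\vartheta(4-x)}{\vartheta(4)},\quad
\omega_5=\frac{\vartheta(2-x)}{\vartheta(2)}.
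\]
Let $V(x)(\xi,\eta)$ be the product of the weights of the $n$ squares between the rows $\xi$ and $\eta$, and set
\[
t(x)=\Big(-\frac{\omega_1}{\omega_4\omega_5}\Big)^nV(x)=\Big(\frac{\vartheta(1)\,\vartheta(x+2)}{\vartheta(x+1)\,\vartheta(x-2)}\Big)^nV(x).
\]
Direct substitution shows that $V(0)$ is a unit shift, $V(x)^*=V(1-\bar x)$, and $\mathsf T=(\vartheta(2)/\vartheta(1))^nV(-1)$.

We use two finite algebraic identities from the exact solution, and nothing else. The matrices $V(x)$ commute with each other \cite[Chapter 14]{B82}, and they satisfy the Baxter--Pearce equation \cite{BP}
\begin{equation}\label{eq:fe}
t(x)\,t(x+1)=1+t(x+3).
\end{equation}
(Conventions for the overall sign of $t$ vary, and that sign plays no role below.) The family therefore has a joint orthonormal eigenbasis. We also write $t$ and $V$ for their eigenvalues.

Put $P=\frac5{2\pi}\log\frac1p$ if $p>0$, and $P=\frac5\pi\log\frac1{|p|}$ if $p<0$. By the quasi-periodicity of $\vartheta$, each eigenvalue $t$ has periods $5$ and $iP$, and $t(1-\bar x)=\overline{t(x)}$. We work on the cylinder $\C/iP\Z$. Modulo $5$:
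\begin{itemize}
\item $t$ vanishes to order at least $n$ at $x=3$, and its only poles, of order at most $n$, are at $-1$ and $2$;
\item if $p<0$, one must add the translates of these three points by $5/2+iP/2$.
\end{itemize}

We also need the weights in the conjugate modulus. Let $w=e^{2\pi x/P}$. Let $q=e^{-2\pi/P}$ if $p>0$ and $q=-e^{-\pi/P}$ if $p<0$, and put $z=|q|^{1/2}$. Define
\[
E(w)=\prod_{k\ge0}(1-q^{5k}w)(1-q^{5k+5}/w),\qquad E_j=\frac{E(q^jw)}{E(q^j)}\quad(1\le j\le4),\qquad E_0=\frac{E(w)}{\sqrt{E(q)E(q^2)}}.
\]
Jacobi's imaginary transformation turns $(\omega_1,\dots,\omega_5)$ into
\begin{equation}\label{eq:conj}
(E_3,\ E_1,\ zw^{-1}E_0,\ wE_4,\ w^{-1}E_2)\quad(p>0),\qquad(E_1,\ E_2,\ zE_0,\ E_3,\ wE_4)\quad(p<0),
\end{equation}
up to a common factor and a factor $w^{\mathrm{const}\cdot(a+c-b-d)}$, neither of which affects $t$. These weights are holomorphic in $z$ near $(-1,1)$. Changing the sign of $z$ conjugates $t$ by $(-1)^{|\xi|}$. Put $\alpha=1/3$ if $p>0$ and $\alpha=1$ if $p<0$. At $z=0$, \eqref{eq:conj} gives
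\begin{equation}\label{eq:z0}
t=(-1)^nV(0)\,w^{W_0-\alpha n}.
\end{equation}

\subsection{The winding number and the spectral gap}

Let $\Sigma_1=\{0\le\Re x\le1\}$ and $\Sigma_2=\{5/2\le\Re x\le7/2\}$, and let $\varphi$ be the golden ratio. Green functions are normalized to have the singularity $-\log|x-x_0|$.

\begin{lem}[Bounds valid for every eigenvalue]\label{lem:apriori}
We have $|t|\le\varphi$ on $\Sigma_1\cup\Sigma_2$. Fix $\delta>0$ and $P_0$. For large $n$, uniformly in $P\le P_0$, we have $|t|\le e^{-cn}$ on $|\Re x-3|\le\frac12-\delta$, and $t$ has no zeros in $|\Re x|\le\frac12-\delta$.
\end{lem}

\begin{proof}
Equation \eqref{eq:fe} and the reflection symmetry give, for real $y$,
\begin{equation}\label{eq:lines}
|t(iy)|^2=1+t(3+iy),\qquad|t(\tfrac52+iy)|^2=1+t(\tfrac12+iy).
\end{equation}
Neither strip contains a pole, and $|t|$ is symmetric about the middle line of each. By the maximum principle, the maxima $M_j$ of $|t|$ on $\Sigma_j$ satisfy $M_1^2\le1+M_2$ and $M_2^2\le1+M_1$. Hence $M_1,M_2\le\varphi$.

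The zero at $3$ improves this to $|t|\le\varphi e^{-nG_{\Sigma_2}(x,3)}$ on $\Sigma_2$. On the smaller strip this Green function is bounded below, uniformly in $P\le P_0$. Finally, for $|\Re x|\le\frac12-\delta$ we get $t(x)t(x+1)=1+O(e^{-cn})$ with $t(x+1)$ finite, so $t(x)\ne0$.
\end{proof}

Let $\nu$ be the winding number of $t(iy)$ as $y$ runs from $0$ to $P$, and define
\[
W=\nu+\alpha n.
\]
As a function of the joint eigenvector, $W$ is a self-adjoint operator with integer spectrum.

Let $D=\{-3/2<\Re x<0\}$, an annulus in the cylinder. Put $G=G_D(\cdot,-1)$ if $p>0$, and $G=G_D(\cdot,-1)+G_D(\cdot,-\frac12+\frac{iP}2)$ if $p<0$. Then
\[
F=\log|t|-nG
\]
is subharmonic in $D$, with singularities exactly at the zeros $x_j$ of $V$. The corresponding eigenvalue of $\mathsf T$ has modulus $\kappa^ne^{F(-1)}$, where $\kappa>0$ depends only on $p$.

\begin{lem}[The winding number controls the eigenvalue]\label{lem:wind}
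Fix a small $\delta>0$ and let $n$ be large. If $p<0$ or $W\le n/6$, then all $x_j$ satisfy $-1-\delta<\Re x_j<-\frac12+\delta$, and
\begin{equation}\label{eq:riesz}
W=\sum_j\Big(1+\frac23\Re x_j\Big)+O(e^{-cn}),\qquad F(-1)=-\sum_jG_D(-1,x_j)+O(e^{-cn}).
\end{equation}
In the remaining case, $F(-1)\le-cW$.
\end{lem}

\begin{proof}
If $x_0\in D$ and $\Re x_0\le-s$, the average of $G_D(\cdot,x_0)$ over the circle $\Re x=-s$ is $\frac{2\pi s}P(1+\frac23\Re x_0)$. Summed over the poles of $G$, the last factor equals $\alpha$. By \eqref{eq:lines} and Lemma~\ref{lem:apriori}, $\log|t|=O(e^{-cn})$ on $\Re x=0$. The argument principle now gives
\begin{equation}\label{eq:mean}
\frac1P\int_0^PF(-s+iy)\,dy=-\frac{2\pi s}P\,W+O(e^{-cn}),\qquad0\le s\le\tfrac14.
\end{equation}

In the first case $t$ has at least $n/3$ zeros in $\Sigma_1$. For $p<0$ they sit at $\frac12+\frac{iP}2$. For $p>0$ their number is $-2\nu\ge n/3$, by reflection. By Lemma~\ref{lem:apriori} and reflection, they lie in $\frac14<\Re x<\frac34$. Hence $|t|\le e^{-cn}$ on $|\Re x-\frac12|\le\frac12-\delta$.

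By \eqref{eq:fe}, $t$ then has no zeros in $|\Re x-\frac52|\le\frac12-\delta$, and by reflection none in $|\Re x+\frac32|\le\frac12-\delta$. This locates the $x_j$. By \eqref{eq:lines}, $F=O(e^{-cn})$ on both boundary circles of $D$. Thus $F=-\sum_jG_D(\cdot,x_j)+O(e^{-cn})$, and \eqref{eq:mean} gives \eqref{eq:riesz}.

In the remaining case, $\log\varphi-F$ is nonnegative and superharmonic in $D$. By \eqref{eq:mean}, its average on $\Re x=-\frac14$ is at least $cW$. The Poisson kernel of $\{-\frac32<\Re x<-\frac14\}$ at the point $-1$ is bounded below. So $\log\varphi-F(-1)\ge c'W$, and $W>n/6$ is large.
\end{proof}

\subsection{Locality of the winding number}

Fix the sign of $p$, and let $z_0\in(0,1)$ be the value of $z$ that corresponds to $\lambda$. We view $W$ as a function of $z\in[0,z_0]$. By \eqref{eq:z0}, it equals $W_0$ at $z=0$.

\begin{lem}[Local expansion]\label{lem:local}
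There are self-adjoint operators $\Phi_I(z)$, supported on intervals $I$, such that:
\begin{itemize}
\item they are translation covariant, do not depend on $n$, and commute with the hard-core constraints;
\item $\|\Phi_I\|+\|\partial_z\Phi_I\|\le Ce^{-c|I|}$;
\item on the space of rows, $\widehat W=\alpha n+\sum_{|I|\le n/4+5}\Phi_I$ is diagonal in the joint eigenbasis, and $\|\widehat W-W\|\le Ce^{-cn}$.
\end{itemize}
\end{lem}

\begin{proof}
Put $\theta=\log w$ and $A(\theta)=t^{-1}\partial_\theta t$, so that $\nu=\frac1{2\pi}\int_{-\pi}^\pi A(iy)\,dy$. Fix $z_1\in(z_0,1)$ and first let $z\in[-z_1,z_1]$.

By Lemma~\ref{lem:apriori} and \eqref{eq:conj}, on a fixed strip $|\Re\theta|<\delta_0$ every eigenvalue has no zeros and is bounded by $C^n$. It has modulus one at $\theta=0$. Harnack's inequality for $Cn-\log|t|$, together with normality, gives $\|A\|\le Cn$ on a smaller strip.

Let $\chi$ map the unit disc conformally onto that strip, with $\chi(0)=0$, and write $A(\chi(v))=\sum_ka_kv^k$. Then
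\[
\|a_k\|\le Cn,\qquad\nu=\sum_kc_ka_k,\qquad|c_k|\le e^{-ck},
\]
where the numbers $c_k$ depend on neither $n$ nor $z$.

\emph{The $a_k$ are local.} After shifting the upper row by one site, $(-1)^nt$ has entries $\prod_jX(\xi_j,\eta_j\mid\xi_{j-1},\eta_{j+1})$, where $X$ is the face weight times $\omega_1/(\omega_4\omega_5)$. The corresponding operator $X_j$ changes site $j$, reads sites $j\pm1$, and equals $1+O(\theta)$.

For $J\subsetneq\Z_n$, let $t_J$ be the product of the $X_j$, $j\in J$, taken in order along each run of consecutive sites. Put
\[
A_J=t_J^{-1}\partial_\theta t_J,\qquad\widehat A_J=\sum_{J'\subset J}(-1)^{|J\setminus J'|}A_{J'}.
\]
Different runs commute, so $\widehat A_J=0$ unless $J$ is an interval. Expanding in the operators $X_j-1$ gives $\widehat A_J=O(\theta^{|J|-1})$ and $A=\sum_J\widehat A_J+O(\theta^{n-1})$. Moreover $\|\widehat A_J\|\le C^{|J|}$ for $\theta$ in a fixed disc and $z$ in a complex neighborhood of $[-z_1,z_1]$. So for $k\le n/4$, the operator $a_k$ is the sum of the translates of an operator on $k+3$ sites. That operator does not depend on $n$, is holomorphic in $z$, and has norm at most $C^{k+1}$.

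\emph{A better density.} Let $\mathbb E_Ia$ be the operator on the sites of $I$ whose entries are those of $a$ between rows vanishing outside $I$. Set
\[
b_k=\mathbb E_{[1,k+3]}a_k-\mathbb E_{[2,k+3]}a_k+n^{-1}\mathbb E_\emptyset a_k.
\]
Applying this to each local term of $a_k$ gives a telescoping sum. It shows that $b_k$ does not depend on $n$, and that $a_k$ is the sum of the translates of $b_k$, compressed to the space of rows.

We may therefore compute $b_k$ on a ring of length $O(k+1)$. For real $z$ this gives $\|b_k\|\le C(k+1)$. For complex $z$ we still have $\|b_k\|\le C^{k+1}$. By the two-constants theorem, $c_kb_k$ decays exponentially in $k$ on a thin complex neighborhood of $[0,z_0]$. By Cauchy's estimate, so does its derivative.

Let $\Phi_I$, for $|I|=k+5$, be the Hermitian part of $c_kb_k$, multiplied on both sides by the projection onto the hard-core constraints inside $I$. These operators have the stated properties.
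\end{proof}

We now quote the spectral flow.

\begin{prop}[Spectral flow \cite{HW,BMNS}]\label{prop:flow}
Let $H(z)=\sum_I\Phi_I(z)$ act on $(\C^2)^{\otimes\Z_n}$, with self-adjoint terms on intervals such that $\|\Phi_I\|+\|\partial_z\Phi_I\|\le Ce^{-c|I|}$. Define $U=U(z_0)$ by
\[
U(0)=1,\qquad\partial_zU=i\Big(\int\mathsf w(y)\,e^{iyH}(\partial_zH)e^{-iyH}\,dy\Big)U,
\]
where $\mathsf w$ is the weight function of \textup{\cite[Corollary 2.8]{BMNS}} for the gap $1/2$.
\begin{itemize}
\item[\textup{(a)}] Suppose that, on a subspace invariant under all $H(z)$, the spectrum avoids $(E,E+\frac12)$ for all $z$. Then, within that subspace, $U$ maps the spectral subspace of $H(0)$ for $(-\infty,E]$ onto that of $H(z_0)$.
\item[\textup{(b)}] Let $A$ be supported on $X$. Discarding all terms except those with $I\subset X_d$ and $|I|\le d$ changes $U^*AU$ and $UAU^*$ by at most $n^Ce^{-cd/\log^2n}\|A\|$.
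\end{itemize}
\end{prop}

Part (a) is \cite[Proposition 2.4]{BMNS}. Part (b) is the locality estimate of \cite[Sections 4 and 5]{BMNS}, obtained from Duhamel's formula and the Lieb--Robinson bounds for $e^{iyH}$ and for $U$.

\subsection{Proof of Theorem \ref{thm:struct}}

Apply Proposition~\ref{prop:flow} to $\widehat W$. On the space of rows its spectrum stays within $Ce^{-cn}$ of the integers. Part (a) gives $W=UW_0U^*$, and part (b) gives (ii). In particular $\ker W\ne0$.

By Lemma~\ref{lem:wind}, $F(-1)=O(e^{-cn})$ when $W=0$, since there are then no zeros $x_j$. When $W\ge1$, the same lemma gives $F(-1)\le-cW$. This proves (i) and shows that $\psi\in\ker W$.

For (iii), let $p>0$. Expanding $G$ in a sine series shows that the function \eqref{eq:gamma} is
\[
\gamma(s)=G(-s+iP/2).
\]
By the maximum principle, $\partial_yG(-s+iy)<0$ for $0<y<P/2$. Hence $\gamma(s)=\min_yG(-s+iy)>0$ on $(0,\frac32)$. Hopf's lemma applied to $\partial_yG$ gives $\gamma''=-\partial_y^2G<0$ there.

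The series \eqref{eq:gamma} also gives $\gamma(s)=\gamma(1-s)+\gamma(2-s)$. It follows that $\gamma(s)\le\gamma(1-s)$ on $[0,\frac12]$ and $\gamma(s)\le\gamma(2-s)$ on $[1,\frac32]$, so the maximum point $s_*$ lies in $[\frac12,1]$. By concavity,
\[
\gamma(1-s_*)\le2\gamma(\tfrac12)-\gh,\qquad\gamma(2-s_*)\le2\gamma(1)-\gh.
\]
Adding these gives $3\gh\le2\gv$, which is the inequality in Theorem~\ref{thm:slow}(iii).

\emph{The gap.} Let $1\le W\le n/6$ and $s_j=-\Re x_j$. By \eqref{eq:riesz} there are at least two zeros, and $-F(-1)\ge\sum_j\gamma(s_j)-o(1)$. If there are exactly two, then $s_1+s_2=\frac32+o(1)$, and concavity bounds the sum below by $\gv-O(\delta)$. If there are more, the sum is at least $3\min\{\gamma(\frac12),\gamma(1)\}-O(\delta)$. This is again at least $\gv-O(\delta)$, because by concavity each of $\gamma(\frac12),\gamma(1)$ is at most twice the other. Since $\delta$ is arbitrary and $F(-1)\le-cn$ for $W>n/6$, the bound $|T|\le e^{-\gv+o(1)}$ follows.

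\emph{The splitting.} Let $W=0$. Since $U$ commutes with $S$, the three eigenvectors in $\ker W$ have $V(0)=\varsigma^{-1}$, where $\varsigma$ runs over the cube roots of unity and $\varsigma=1$ belongs to $\psi$.

The fluxes of $G$ through the two boundary circles are $2\pi/3$ and $4\pi/3$. So there is a holomorphic function $B$ on $D$ with $|B|=e^{-3G}$ and $B(0)=1$. It is real on the line $\operatorname{Im}x=P/2$. The function $F=\log|tB^{n/3}|$ is harmonic. By \eqref{eq:lines} and Cauchy's estimate, its boundary values are exponentially small together with their derivatives. Hence $tB^{n/3}$ is almost constant on $\overline D$:
\begin{equation}\label{eq:tB}
1/t=(-1)^n\varsigma B^{n/3}\,(1+O(e^{-cn})).
\end{equation}

Let $\mathcal L=\log(1+1/t)$. Equation \eqref{eq:fe} and reflection give
\[
\log|t(iy)|=\Re\mathcal L(-1+iy),\qquad\log|t(-\tfrac32+iy)|=\Re\mathcal L(-\tfrac12+iy).
\]
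Extend $G$ by odd reflection, and let $g=2\,\partial G/\partial x$, the complex derivative. This function is meromorphic with period $3$, and has simple poles at $\pm1$. The Poisson kernel of $D$ at $-1$ is $-g/2\pi$ on the right boundary and $g/2\pi$ on the left one.

Write $F(-1)$ as a Poisson integral and move both contours to $\Re x=-s_*$. The only pole that can be met, that of $g(x-1)$ at $-1$, is cancelled by the zero of $\mathcal L$. We obtain
\[
F(-1)=\Re\frac1{2\pi i}\int_{\Re x=-s_*}\big(g(x-1)-g(x+1)\big)\,\mathcal L(x)\,dx.
\]
On this contour $|B|$ has a unique maximum $e^{-3\gh}$, at the nondegenerate saddle point $-s_*+iP/2$. There the bracket equals $\gamma'(1-s_*)-\gamma'(2-s_*)>0$. By \eqref{eq:tB} and Laplace's method,
\[
F(-1)=\pm(c\Re\varsigma+o(1))\,n^{-1/2}e^{-\gh n},
\]
with a sign that does not depend on $\varsigma$. The two eigenvectors with $\varsigma\ne1$ are complex conjugate, so they have the same eigenvalue for $Q$. Comparing with $\varsigma=1$ gives $\Delta\asymp n^{-1/2}e^{-\gh n}$.\qed

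\section{Proofs of the main results}\label{sec4}

\subsection{General tools}

Deleting $j$ sites from a graph lowers its partition function by a factor of at most $(1+\lambda)^j$. Hence two systems that coincide after deleting $j$ sites have partition functions within a factor $C^j$. We refer to this as \emph{finite energy}.

Call a positive vector $v$ \emph{smooth} if $v(\xi)\le Cv(\xi')$ whenever the rows $\xi,\xi'$ differ at one site. Applying two factors, each equal to $T$ or $T\tp$, to a nonzero nonnegative vector gives a smooth vector. Indeed, after one factor, removing a particle lowers an entry by at most a factor $\sqrt\lambda$. After the second factor we can also add a particle, by first removing its neighbor in the adjacent row. In particular $\psi$ is smooth, so $\psi\ge C^{-n}$. If $v$ is smooth and $A$ is supported on $X$, then on every row
\begin{equation}\label{eq:smooth}
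|Av|\le C^{|X|+1}\|A\|\,v.
\end{equation}

\begin{prop}[Factorization of entropy {\cite[Proposition 2.1]{C}}]\label{prop:cesi}
Let $\mathcal F_1,\mathcal F_2$ be $\sigma$-algebras on a finite probability space with measure $\mu$. Suppose that $|\mu(A\cap B)-\mu(A)\mu(B)|\le\eps\mu(A)\mu(B)$ for all $A\in\mathcal F_1$ and $B\in\mathcal F_2$, with $\eps$ small. Then for all $f\ge0$,
\[
\Ent f\le(1+C\eps)\,\mu\big[\Ent(f\mid\mathcal F_1)+\Ent(f\mid\mathcal F_2)\big].
\]
\end{prop}

We write $\mu_B$, $\Var_B$ and $\Ent_B$ for the measure, variance and entropy conditional on the sites outside $B$.

\begin{lem}[Relaxation in a band, cf.\ \cite{M,BKMP}]\label{lem:band}
If $B\subsetneq\Lambda$ is a union of $j$ rows, then $\mu[\Var_Bf]\le C^jN^3\mathcal E(f,f)$.
\end{lem}

\begin{proof}
Take independent samples $\sigma,\sigma'$ from $\mu_B$. Let $\sigma^i$ be empty in columns $0$ and $i$ of $B$, equal to $\sigma'$ in the columns between $0$ and $i$, and equal to $\sigma$ in the others. By finite energy its law is at most $C^j\mu_B$. Consecutive terms of the sequence $\sigma,\sigma^1,\dots,\sigma^{3L-1},\sigma'$ are joined by $O(j)$ single-site moves, first deletions and then insertions. The intermediate configurations also have laws at most $C^j\mu_B$. Apply the Cauchy--Schwarz inequality to $f(\sigma)-f(\sigma')$.
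\end{proof}

\subsection{Proof of Theorem \ref{thm:fast}}

Let $\lambda<\lambda_c$. Then $\ker W$ is spanned by $\psi$, which equals $Ue_\emptyset$ up to a phase. The next lemma is where positivity enters.

\begin{lem}[Nonnegative vectors overlap with the vacuum]\label{lem:overlap}
If $v\ge0$ is a unit vector with $\|\one_{W\le k}v\|\ge\frac12$, then $\langle v,\psi\rangle\ge\frac14\exp(-Ck\log^4n)$.
\end{lem}

\begin{proof}
The case $k=0$ is immediate. For $k\ge1$ there is a row $\xi$ with $|\xi|\le k$ and $|\langle v,Ue_\xi\rangle|\ge\frac12(n+1)^{-k/2}$. Up to a phase, $Ue_\xi=\prod_{i\in\xi}A_i\,\psi$, where $A_i$ is the flip of site $i$ conjugated by $U$.

By Theorem~\ref{thm:struct}(ii) we can write $A_i=\sum_{r\ge0}A_{i,r}$, where $\|A_{i,r}\|\le2e^{-r}$ and $A_{i,r}$ is supported on $C(r+1)\log^3n$ sites. Expand the product. For a suitable $C_1$, the terms with $\sum_ir_i>C_1k\log n$ have total norm at most $\frac14(n+1)^{-k/2}$. The other terms have total norm at most $C^k$, and each is supported on $Ck\log^4n$ sites. Since $v\ge0$, \eqref{eq:smooth} bounds their contribution by $\exp(Ck\log^4n)\langle v,\psi\rangle$.
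\end{proof}

\begin{prop}[Mixing on cylinders]\label{prop:cyl}
For $h\ge C\log^5n$ and all rows $\xi,\eta$,
\[
T^h(\xi,\eta)=\psi(\xi)\psi(\eta)\big(1+O(e^{-mh/2})\big).
\]
\end{prop}

\begin{proof}
Let $d(h)=\log(\|T^he_\xi\|/\psi(\xi))$, so that $0\le d(h)\le Cn$. Put $h_0=\lceil C_2\log^4n\rceil$ and $k=\lfloor(d(h)+1)/(mh_0)\rfloor$. Let $v$ be the unit vector proportional to $T^{h+h_0}e_\xi$.

Since $\|T^{h+h_0}e_\xi\|\ge\psi(\xi)$, Theorem~\ref{thm:struct}(i) gives
\[
\|\one_{W>k}v\|\le e^{-m(k+1)h_0+d(h)}\le1/e.
\]
By Lemma~\ref{lem:overlap}, if $C_2$ is large,
\[
d(h+h_0)=-\log\langle v,\psi\rangle\le\log4+\tfrac12(d(h)+1).
\]
After $O(\log n)$ iterations we reach $h_1=O(\log^5n)$ with $d(h_1)\le5$, for every $\xi$. By normality the same holds for $T\tp$. The spectral gap then bounds the relative error by $e^{10}e^{-m(h-2h_1)}$.
\end{proof}

\begin{prop}[Mixing in rectangles]\label{prop:rect}
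Let $R$ be a rectangle of width $w$, and take two boundary conditions that differ only in the row above $R$. The two laws of the part of $R$ at distance at least $d$ from that row have ratio $1+O(we^{-cd/w^{1/4}})$, whenever $we^{-cd/w^{1/4}}\le1$. The same holds for the other three sides.
\end{prop}

\begin{proof}
The symmetries $(i,j)\mapsto(j,i)$ and $(i,j)\mapsto(-i,-j)$ reduce all four sides to the top one. Let $h=h(w)=\lceil\log^6(w+2)\rceil$, and consider the middle row of a $w\times(2h+1)$ rectangle. Let $\delta(w)$ be the largest number such that its laws under any two boundary conditions can be coupled to agree with probability $\delta(w)$. By the Markov property, applied every $h+1$ rows, the two laws in the statement are at total variation distance at most
\begin{equation}\label{eq:doeblin}
\exp\big(-\delta(w)\,(d/(h+1)-3)\big).
\end{equation}
Finite energy gives $\delta(w)>0$. We now bound $\delta(w)$ for large $w$.

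\emph{Step 1: a crude bound.} Close the rectangle into a cylinder by adding one column. By Proposition~\ref{prop:cyl}, the middle row of the cylinder has law $(1+o(1))\psi^2$, whatever the top and bottom boundary rows. By finite energy along the vertical sides, in the rectangle each middle row $\eta$ with empty ends has probability at least $C^{-h}\psi(\eta)^2$. These rows have $\psi^2$-mass at least $c$. Hence $\delta(w)\ge C^{-h(w)}$.

\emph{Step 2: coupling most of the row.} Apply Step 1 and \eqref{eq:doeblin} horizontally, with $2h+1$ in the role of the width. The influence of the vertical sides decays over a distance $\exp(O((\log\log w)^6))$. It is therefore $o(1)$ at distance
\[
r(w)=\big\lceil\exp\big((\log\log w)^7\big)\big\rceil.
\]
The measure on the cylinder is a mixture of measures on the rectangle that differ only along the vertical sides. So, under any boundary condition, the middle row without $r(w)$ sites at each end has law within $o(1)$ of the corresponding marginal of $\psi^2$.

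\emph{Step 3: closing the gaps.} Couple two samples as in Step 2. At each end of the middle row, resample both configurations in the rectangle of width $r(w)$ and height $2h(r(w))+1$ centered on the uncoupled segment, again using the coupling of Step 2. Resampling preserves both marginals. With probability $1-o(1)$, the middle rows now agree outside four fixed gaps of $r(r(w))=o(\log w)$ sites each.

Resample the gaps once more. By finite energy they can be made empty in both configurations with probability $w^{-o(1)}$. Thus $\delta(w)\ge w^{-o(1)}$, and \eqref{eq:doeblin} is at most $Ce^{-cd/w^{1/4}}$.

\emph{Step 4: ratios.} Adding one particle to the upper boundary amounts to conditioning on the event $E$ that its neighbors in $R$ are empty, and $E$ has probability at least $c$. This multiplies the probability of a configuration $\eta$ on the lower part by $\mu_R(E\mid\eta)/\mu_R(E)$. By the total variation bound, applied from below, this ratio is $1+O(e^{-cd/w^{1/4}})$. The two boundary conditions are joined by $O(w)$ such changes.
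\end{proof}

Changing the four sides of a large square one at a time, we see that the law near its center is asymptotically independent of the boundary condition. This proves Theorem~\ref{thm:fast}(iii).

For (i) and (ii), let $\mathsf c(B)$ be the least constant such that
\[
\Ent_Bf\le\mathsf c(B)\sum_{v\in B}\mu_B[\Ent_vf]
\]
for all $f\ge0$ and all boundary conditions. We run the standard recursion \cite{M,C}.

Let $R$ be a rectangle whose longer side $\ell$ is large. There are $c\sqrt\ell$ ways to write $R=A\cup B$ by cutting that side, such that $A$ and $B$ have length at most $3\ell/4$, and the overlaps $A\cap B$ are pairwise disjoint and have thickness at least $\sqrt\ell$. By Proposition~\ref{prop:rect}, Proposition~\ref{prop:cesi} applies to the $\sigma$-algebras of $R\setminus A$ and $R\setminus B$, with $\eps=O(\ell e^{-c\ell^{1/4}})$. Averaging over the decompositions gives
\[
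\mathsf c(R)\le(1+C\ell^{-1/2})\max_{A,B}\{\mathsf c(A),\mathsf c(B)\}.
\]
The side lengths decrease geometrically under iteration, so $\sup_R\mathsf c(R)<\infty$.

On $\Lambda$, take four almost equally spaced rows. By Proposition~\ref{prop:cyl}, one opposite pair is independent of the other up to a ratio $1+o(1)$. Proposition~\ref{prop:cesi} and the tensorization of entropy reduce $\mathsf c(\Lambda)$ to the constant of a cylinder, at the cost of a bounded factor. In each cylinder do the same with four columns, using Proposition~\ref{prop:rect}. This reduces the problem to rectangles, so $\mathsf c(\Lambda)\le C$.

By convexity, one step of the dynamics contracts relative entropy by a factor $1-c/N$. The initial relative entropy is $O(N)$, so Pinsker's inequality gives $\tmix=O(N\log N)$. The same argument proves (ii). Linearizing the entropy inequality gives $\rho\ge c/N$, and a function of one site gives $\rho\le C/N$. The bound $\tmix\ge cN\log N$ holds on every graph of bounded degree \cite{HS}.\qed

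\subsection{The three phases and the lower bounds in Theorem \ref{thm:slow}}

From now on $\lambda>\lambda_c$, and $\pi=\psi^2$ is a probability measure on rows. The next lemma produces approximate indicators of the three phases.

\begin{lem}[Phase coordinates]\label{lem:phases}
There are bounded real functions $u_0,u_1,u_2$ on rows, with sum one and permuted cyclically by $S$, such that the vectors $\chi_a=\sqrt3\,u_a\psi$ form an orthonormal basis of $\ker W$. Moreover:
\begin{itemize}
\item[\textup{(i)}] $u_a^+=u_a+Cn\Delta$ satisfies $u_a^+\ge|u_a|$, the vector $u_a^+\psi$ is smooth, and $\pi(u_a^+u_b^+)=O(n\Delta)$ for $a\ne b$;
\item[\textup{(ii)}] $Q^j(\xi,\eta)\ge\Delta\,\psi(\xi)\psi(\eta)$ for all $j\ge Cn$ and all rows $\xi,\eta$;
\item[\textup{(iii)}] for each periodic row $\zeta$, the vector $Ue_\zeta$ is within $O(e^{-n^{1/3}})$ of a multiple of some $\chi_a$.
\end{itemize}
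\end{lem}

\begin{proof}
Let $\varpi=e^{2\pi i/3}$, and let $y\psi$ be a unit vector in $\ker W$ with $y(S\xi)=\varpi y(\xi)$. Since $\psi\ge C^{-n}$, for $j\ge j_0=C_3n$ we have
\begin{equation}\label{eq:kernel}
0\le\frac{Q^j(\xi,\eta)}{\psi(\xi)\psi(\eta)}=1+2(1-\Delta)^j\Re\big(y(\xi)\overline{y(\eta)}\big)+O(\Delta^2).
\end{equation}
Taking $j=j_0$ and $\eta=S\xi$ gives $|y|^2\le1+O(n\Delta)$. Since $\pi(|y|^2)=1$, some row $\eta_0$ has $|y(\eta_0)|\ge1$, and we choose the phase of $y$ so that $y(\eta_0)>0$. Set
\[
u_a=\tfrac13\big(1+2\Re(\varpi^{-a}y)\big).
\]
The $\chi_a$ are then orthonormal. Taking $\eta=S^a\eta_0$ in \eqref{eq:kernel} gives $u_a\ge-O(n\Delta)$. The function $\sum_{a<b}u_au_b=\frac13(1-|y|^2)$ has mean zero, which yields the bound on $\pi(u_a^+u_b^+)$. Also $Q(u_a^+\psi)=(u_a^++O(\Delta))\psi$ is comparable to $u_a^+\psi$, so the latter is smooth. This proves (i).

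For $j\ge2j_0$, the nonnegativity of \eqref{eq:kernel} at $j_0$ shows that its value at $j$ is at least $1-(1-\Delta)^{j-j_0}-O(\Delta^2)\ge\Delta$. This proves (ii).

For (iii), let $O$ be the occupation variable of a site occupied in $\zeta$, conjugated by $U$. Its compression to $\ker W$ is the rank-one projection onto $Ue_\zeta$. By Theorem~\ref{thm:struct}(ii), $O$ is within $e^{-n^{1/3}}$ of an operator supported on $O(\sqrt n)$ sites. By \eqref{eq:smooth} and (i), for $a\ne b$,
\[
|\langle\chi_a,O\chi_b\rangle|\le e^{-n^{1/3}}+C^{\sqrt n}n\Delta.
\]
So this projection is almost diagonal in the basis $(\chi_a)$, which is (iii).
\end{proof}

For small $\eps>0$ define the disjoint sets of \emph{pure rows}
\[
\mathcal G_a(\eps)=\{\xi:\ u_b^+(\xi)\le e^{\eps n}\Delta\text{ for both }b\ne a\}.
\]
Some $u_a$ is always at least $1/3$. So Lemma~\ref{lem:phases}(i) and Markov's inequality give
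\begin{equation}\label{eq:pure}
\pi\Big(\bigcup_a\mathcal G_a(\eps)\Big)\ge1-Cne^{-\eps n}.
\end{equation}
By smoothness, changing one site of a row in $\mathcal G_a(\eps)$ gives a row in $\mathcal G_a(2\eps)$.

Take $n=3L$. Let $\mathcal B_1$ be the event that two even rows of $\Lambda$ lie in $\mathcal G_a(2\eps)$ and $\mathcal G_b(2\eps)$ for some $a\ne b$. Let $\mathcal B_2$ be the event that no even row lies in $\bigcup_a\mathcal G_a(\eps)$, and put $\mathcal B=\mathcal B_1\cup\mathcal B_2$. Let $\mathcal X_a$ consist of the configurations outside $\mathcal B$ that have an even row in $\mathcal G_a(\eps)$. These three sets partition the complement of $\mathcal B$, they are permuted by translation, and no single move joins two of them.

\emph{Two horizontal interfaces.} Let $J_a$ be the coordinate projection onto $\mathcal G_a(2\eps)$. For $a\ne b$, $j\le K$ and $\xi\in\mathcal G_a(2\eps)$,
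\[
(Q^jJ_b\psi)(\xi)\le2\,Q^j(u_b^+\psi)(\xi)\le2\big(u_b^+(\xi)+Cj\Delta\big)\psi(\xi)\le4e^{2\eps n}\Delta\,\psi(\xi).
\]
The same holds with $a$ and $b$ exchanged, so Schur's test gives $\|J_aQ^jJ_b\|\le4e^{2\eps n}\Delta$.

If $j\ge K/2$, then by \eqref{eq:count} the matrix $Q^j$ is within $\Delta$, in trace norm, of a matrix of rank $n^C$. In that case the trace norm of $J_aQ^jJ_b$ is at most $n^Ce^{2\eps n}\Delta$. One of $j$ and $K-j$ is at least $K/2$, and $\Tr Q^K\ge1$. Therefore
\[
\mu(\mathcal B_1)\le K\sum_{a\ne b}\sum_{j=1}^{K-1}\Tr\big(J_aQ^jJ_bQ^{K-j}\big)\le n^Ce^{4\eps n}\Delta^2.
\]

\emph{No pure row.} Let $J$ project onto the complement of $\bigcup_a\mathcal G_a(\eps)$. Write $K$ as a sum of boundedly many integers $j_i$, each of order $n$ and with $2\gv j_i\le\eps n$. By \eqref{eq:pure}, \eqref{eq:count} and Theorem~\ref{thm:struct}(iii),
\[
\Tr(JQ^{j_i}J)\le Cne^{-\eps n}+e^{-2\gv j_i+o(n)}\le e^{-2\gv j_i+o(n)}.
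\]
These matrices are positive semidefinite, so
\[
\mu(\mathcal B_2)\le\Tr\prod_i(JQ^{j_i}J)\le e^{-2K\gv+o(n)}.
\]

Letting $\eps\to0$ slowly, we get $\mu(\mathcal B)\le e^{-\Gamma+o(L)}$ and $\mu(\mathcal X_a)=\frac13-o(1)$. The conductance bound \cite{LPW} gives the lower bounds on $1/\rho$ and $\tmix$. By stationarity, the chain started from $\mu(\cdot\mid\mathcal X_0)$ visits $\mathcal B$ within $j$ steps with probability at most $4j\mu(\mathcal B)$. It must do so to reach $\mathcal X_1\cup\mathcal X_2$. This proves the lower bounds on the tunneling times.

\subsection{The upper bounds in Theorem \ref{thm:slow}}

The key estimate says that any two rows can be joined across a thin band at the price of one interface.

\begin{prop}[Cost of joining two rows]\label{prop:wall}
Let $\eps>0$ be small, $h_1=\lceil\eps n\rceil$, and $\beta(\xi)=\big\||T|^{h_1}e_\xi\big\|$. For large $n$ there is an even $h\in[2h_1,C\eps n]$ such that for all rows $\xi,\eta$,
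\[
T^h(\xi,\eta)\ge e^{-(\gh+C\eps)n}\beta(\xi)\beta(\eta).
\]
The constant $C$ does not depend on $\eps$.
\end{prop}

\begin{proof}
Let $v$ and $v'$ be the unit vectors proportional to $(T\tp)^{h_1}e_\xi$ and $T^{h_1}e_\eta$. They are smooth, and we must bound $\langle v,T^{h-2h_1}v'\rangle$ from below. Since $\beta\ge\psi\ge C^{-n}$, there is $k=k(\eps)\ge1$ such that $\|\one_{W\le k}v\|$ and $\|\one_{W\le k}v'\|$ are at least $\frac12$.

Cut $\Z_n$ into $r=\lceil k/\eps\rceil$ \emph{windows}. Their lengths are multiples of three that differ by at most three, and windows of equal length are consecutive. We write $\ell$ for either length, so $k\ell\le2\eps n$. The $\lceil\sqrt n\rceil$ sites at each end of a window are its \emph{margins}, and the rest is its \emph{core}. We identify a configuration on the core with the row of $\Z_\ell$ that has empty margins.

Choose multiples of six $h_2\sim\eps n/r$ and $H\sim C_4n/r$, with $C_4$ so large that Lemma~\ref{lem:phases}(ii) applies to $Q_\ell^{H/2}$. We will take $h=2h_1+2h_2+H$.

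\emph{Step 1: good rows of a window.} Work on $\Z_\ell$. Let $\mathcal T_a$ be the set of rows $\xi$ with empty margins such that
\[
|u_b(\xi)|\le\tfrac1{100}\ \text{ for }b\ne a,\qquad\big\|\one_{W\ge1}|T|^{h_2/2}e_\xi\big\|\le\tfrac12\psi(\xi),
\]
and put $\phi_a=\psi\one_{\mathcal T_a}$. Since $6\mid h_2$, the operator $T^{h_2}$ is $1+o(1)$ on $\ker W$. So for $\xi,\xi'\in\mathcal T_a$,
\begin{equation}\label{eq:good}
T_\ell^{h_2}(\xi,\xi')\ge\Big(3\sum_bu_b(\xi)u_b(\xi')-\tfrac14-o(1)\Big)\psi(\xi)\psi(\xi')\ge\phi_a(\xi)\phi_a(\xi').
\end{equation}

Sample a row from $\chi_a^2$ and erase its margins. The result lies in $\mathcal T_a$ with probability $1-e^{-cn}$. Indeed, \eqref{eq:pure} and \eqref{eq:count} show that the two conditions fail with exponentially small probability, and erasing the margins changes $u_b^+$ and $\psi$ only by factors $C^{\sqrt n}$.

For a periodic row $\zeta$, let $\nu_\zeta$ be the law of the core under $|U_\ell e_\zeta|^2$. By Lemma~\ref{lem:phases}(iii) and smoothness, there is $a=a(\zeta)$ such that
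\begin{equation}\label{eq:nu}
\nu_\zeta(\mathcal T_a)\ge1-e^{-n^{1/4}},\qquad\nu_\zeta\le C^{\sqrt n}\psi^2,\qquad\text{and hence}\qquad\|\phi_a\|\ge C^{-\sqrt n}.
\end{equation}

\emph{Step 2: $v$ overlaps with a pattern of phases.} For $\mathbf a=(a_1,\dots,a_r)$ let $\phi_{\mathbf a}=\bigotimes_i\phi_{a_i}$, a vector on the rows of $\Z_n$. We claim that
\begin{equation}\label{eq:pattern}
\langle v,\phi_{\mathbf a}\rangle\ge e^{-C\eps n}\quad\text{for some $\mathbf a$ with $O(k)$ changes of value.}
\end{equation}
By \eqref{eq:count} there is a row $\zeta$ with $W_0(\zeta)\le k$ and $|\langle v,U_ne_\zeta\rangle|\ge n^{-Ck}$. On all but $O(k)$ windows, $\zeta$ coincides with a periodic row $\zeta_i$. Call these windows \emph{regular} and set $a_i=a(\zeta_i)$ on them. On the other windows choose any value of $a(\cdot)$. The resulting sequence has $O(k)$ changes.

Apply Theorem~\ref{thm:struct}(ii), with $d=\lfloor\sqrt n/2\rfloor$, to the indicators of events on the regular cores, both on $\Z_n$ and on each $\Z_\ell$. It shows that the joint law of these cores under $|U_ne_\zeta|^2$ is within $e^{-n^{1/4}}$ of $\bigotimes_i\nu_{\zeta_i}$ in total variation. Let $\bar v^2$ be the marginal of $v^2$ on the regular cores. The Cauchy--Schwarz inequality and \eqref{eq:nu} give
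\[
n^{-Ck}\le\sum_{(\eta_i)\in\prod\mathcal T_{a_i}}\bar v\big((\eta_i)\big)\prod_i\sqrt{\nu_{\zeta_i}(\eta_i)}+O\big(e^{-n^{1/4}/2}\big),
\]
where $i$ ranges over the regular windows. The error term is negligible. Only $O(k\ell+r\sqrt n)$ sites lie outside the regular cores. So the smoothness of $v$ and \eqref{eq:nu} bound the sum by $C^{k\ell+r\sqrt n}\langle v,\phi_{\mathbf a}\rangle$. This proves \eqref{eq:pattern}. In the same way we obtain a pattern $\mathbf b$ for $v'$.

\emph{Step 3: a thin interface between two patterns.} We show that
\begin{equation}\label{eq:thin}
\langle\phi_{\mathbf a},T_n^H\phi_{\mathbf b}\rangle\ge e^{-(\gh+C\eps)n}.
\end{equation}
The idea is to repeat the interface of a short ring, by transferring in the horizontal direction.

Consider a window of the band of height $H$, with bottom and top rows weighted by $\phi_a$ and $\phi_b$. Let $A_{ab}$ be its horizontal transfer matrix, divided by $\kappa^{\ell H}$. It is indexed by the hard-core configurations of a column of $H-1$ interior sites. By Theorem~\ref{thm:struct}(i),
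\[
\Tr A_{ab}\sim\langle\phi_a,T_\ell^H\phi_b\rangle,\qquad\Tr\prod_iA_{a_ib_i}\sim\langle\phi_{\mathbf a},T_n^H\phi_{\mathbf b}\rangle.
\]
By Lemma~\ref{lem:phases}(ii) and \eqref{eq:nu}, $\Tr A_{ab}\ge e^{-\gh\ell-o(n)}$.

By finite energy, all entries of a power $A_{ab}^j$ are within a factor $C^H$ of each other. So each entry is at least $C^{-H}\spr(A_{ab})^j$, where $\spr$ is the spectral radius. The product above consists of $O(k)$ runs of equal matrices, and $kH\le C\eps n$. Hence \eqref{eq:thin} follows once we prove
\begin{equation}\label{eq:spr}
\spr(A_{ab})\ge e^{-\gh\ell-o(n)}.
\end{equation}

Over the first $g=\lfloor\sqrt n\rfloor-1$ horizontal steps the top and bottom rows are empty. Identify their sites, so that a column becomes a row of $\Z_H$ with one prescribed empty site. Let $\Pi$ project onto such rows. By the symmetry $(i,j)\mapsto(j,i)$,
\[
A_{ab}=(\Pi T_H\Pi)^gA'
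\]
for a nonnegative matrix $A'$. This $A'$ is a sum of at most $4^\ell$ matrices, each entrywise at most $C^\ell\,\Pi T_H^{\ell-g}\Pi$. So $\|A'\|\le C^\ell$. Put $\widetilde A=\Pi T_H^g\Pi A'$. By finite energy, $A_{ab}\le\widetilde A\le C^gA_{ab}$ entrywise.

Let $s_1\ge s_2\ge\cdots$ be the singular values of $\widetilde A$, so $s_1\le C^\ell$. Fix a large constant $M$, and apply \eqref{eq:count} on $\Z_H$ with a cutoff of order $M\sqrt n$. This gives $s_{R+1}\le e^{-Mn}$ for some $R=e^{O(M\sqrt n\log n)}$. By Weyl's product inequality, every eigenvalue of $\widetilde A$ beyond the largest $2R$ has modulus at most $(s_1s_{R+1})^{1/2}$. Therefore
\[
e^{-\gh\ell-o(n)}\le\Tr\widetilde A\le2R\spr(\widetilde A)+2^HC^\ell e^{-Mn/2}.
\]
For large $M$ the last term is negligible. Since $\spr(\widetilde A)\le C^g\spr(A_{ab})$, we obtain \eqref{eq:spr}.

\emph{Step 4: conclusion.} By \eqref{eq:good} and finite energy at the $r$ junctions between windows,
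\[
T_n^{h_2}\ge C^{-rh_2}\phi_{\mathbf a}\phi_{\mathbf a}\tp\ge e^{-C\eps n}\phi_{\mathbf a}\phi_{\mathbf a}\tp
\]
entrywise, and likewise for $\mathbf b$. Hence
\[
\langle v,T^{H+2h_2}v'\rangle\ge e^{-C\eps n}\,\langle v,\phi_{\mathbf a}\rangle\,\langle\phi_{\mathbf a},T^H\phi_{\mathbf b}\rangle\,\langle\phi_{\mathbf b},v'\rangle,
\]
and \eqref{eq:pattern} and \eqref{eq:thin} complete the proof.
\end{proof}

We now sweep $\Lambda$ from bottom to top. Take $n=3L$ and $j=h/2$. Since $Q^j=T^hS^j$ and $\beta$ is shift invariant, Proposition~\ref{prop:wall} bounds $Q^j$ from below. In the other direction, the Cauchy--Schwarz inequality gives $Q^i(\xi,\eta)\le\beta(\xi)\beta(\eta)$ for all $i\ge h_1$.

Let $\sigma,\sigma'$ be independent samples from $\mu$, and number the even rows modulo $K$. For $0\le i\le K-2j$ define $\sigma^i$ as follows. It agrees with $\sigma'$ from even row $0$ to even row $i$. It agrees with $\sigma$ from even row $i+j$ to even row $K-j$. In the two remaining bands it is sampled from the conditional Gibbs measure.

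Let $\eta_1,\eta_2$ be the bottom and top rows of the first region, and $\xi_1,\xi_2$ those of the second. The law of $\sigma^i$ has density
\[
\frac{Q^{K-i}(\eta_2,\eta_1)\;Q^{i+2j}(\xi_2,\xi_1)}{\Tr Q^K\;Q^j(\eta_2,\xi_1)\;Q^j(\xi_2,\eta_1)}\le e^{2(\gh+C\eps)n}
\]
with respect to $\mu$, because the factors $\beta$ cancel.

Two consecutive terms $\sigma^-,\sigma^+$ of the sequence $\sigma,\sigma^0,\dots,\sigma^{K-2j},\sigma'$ agree outside a fixed set $B$ of $O(\eps n)$ rows. Thus $\mu_Bf$ takes the same value at both, and by Lemma~\ref{lem:band},
\[
\mathbb E\big(f(\sigma^-)-f(\sigma^+)\big)^2\le4e^{2(\gh+C\eps)n}\mu[\Var_Bf]\le e^{(2\gh+C\eps)n}\,\mathcal E(f,f).
\]
Summing along the sequence with the Cauchy--Schwarz inequality gives $\Var f\le e^{(2\gh+C\eps)n}\mathcal E(f,f)$. Since $\eps$ is arbitrary,
\[
1/\rho\le e^{6L\gh+o(L)}.
\]
Finally, $\tmix\le CN/\rho$ \cite{LPW}. From any starting point, the chain lies in $\mathcal X_1$ after $\tmix$ steps with probability at least $\frac1{12}-o(1)$. So the expected tunneling times are $O(\tmix)$, and Markov's inequality gives the bounds in probability. This completes the proof of Theorem~\ref{thm:slow}.\qed

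\end{document}
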